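\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}} \newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Cyclic Coverings of Odd Degree]
{Monodromy of Cyclic Coverings of Odd Degree and Hilbert Modular Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 22E40. Secondary: 20F36, 33C05}

\begin{abstract}
We decide whether the monodromy is arithmetic for every family of cyclic coverings of the projective line which has odd degree and a cusp. No condition is placed on the number of branch points or on the ramification. The only thin groups are the triangle groups $(d,\infty,\infty)$ with $d\geq 5$. The central case is that of four branch points, where we show that infinitely many Gauss hypergeometric groups are commensurable with Hilbert modular groups.
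\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a subgroup of $GL_N(\Z)$ with Zariski closure $\mathcal G$. One calls $\Gamma$ {\bf arithmetic} when its index in $\mathcal G(\Z)$ is finite, and {\bf thin} otherwise \cite{Sar}. Griffiths and Schmid \cite{GS} asked whether monodromy groups of families of projective varieties are arithmetic. Cyclic coverings of the line give the best known counterexamples, namely the non-arithmetic triangle groups and the non-arithmetic lattices of Deligne and Mostow \cite{DM}. They also give many arithmetic groups, and the problem is to tell the two kinds apart (see \cite{Mc} and \cite[Question (Q3)]{MN}).

Fix $d\geq 3$, $n\geq 4$ and integers $k=(k_1,\dots,k_n)$ such that
\begin{equation}\label{data}
d\nmid k_i \text{ for all } i,\qquad d\mid k_1+\cdots+k_n,\qquad \gcd(d,k_1,\dots,k_n)=1 .
\end{equation}
For distinct $z_1,\dots,z_n\in\C$, let $\mathcal X$ be the compact Riemann surface of
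\[ Y^d=(Z-z_1)^{k_1}\cdots (Z-z_n)^{k_n}. \]
Thus $n$ is the total number of branch points. (Placing one of them at infinity alters the monodromy group only by deck transformations.) As the $z_i$ vary, the pure braid group $P_n$ acts on $H_1(\mathcal X,\Z)$. Let $V\subset H_1(\mathcal X,\Q)$ be the part on which the deck group acts through primitive $d$-th roots of unity, and let $\Gamma(k,d)$ be the image of $P_n$ in $GL(V)$. The rest of the homology comes from coverings of smaller degree. If $d$ is prime, $V$ is the whole homology.

A {\bf cusp} is a non-empty proper subset $S\subset\{1,\dots,n\}$ with $d\mid\sum_{i\in S}k_i$. A cusp exists exactly when some local monodromy has infinite order on $V$. By the pigeon-hole principle there is one whenever $n>d$.

Venkataramana \cite{Ve2,Ve3} proved that the monodromy is arithmetic if all the $k_i$ are prime to $d$ and $n>2d$. Menet and Nguyen \cite{MN} proved that $\Gamma(k,d)$ is arithmetic if $n\geq5$, $d\neq 3,4,6$, and there is a cusp $S$ such that each of $S$ and its complement either has two elements or carries exponents generating $\Z/d\Z$. Both proofs rest on a Heisenberg group attached to the cusp.

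For $n=4$ there is no Heisenberg group, and the degeneration provides only a cyclic group of unipotent elements. Here $\Gamma(k,d)$ is the monodromy group of a Gauss hypergeometric equation. Those which are discrete in $PSL_2(\R)$ are known \cite{Kn}, and by Takeuchi \cite{Ta} only finitely many discrete triangle groups are arithmetic. One might therefore expect thinness to be the rule for four points. In odd degree, and in the presence of a cusp, it is the exception.

\begin{theorem}\label{main}
Suppose that $d$ is odd and that the family has a cusp. Then $\Gamma(k,d)$ is thin if and only if $n=4$, $d\geq5$ and $k$ is congruent modulo $d$ to a permutation of $(l,l,-l,-l)$ for some $l$.

In the thin case a Galois conjugate of $\Gamma(k,d)$ is, up to scalars, the triangle group $(d,\infty,\infty)$.
\end{theorem}

For example, the curves
\[ Y^5=(Z-z_1)(Z-z_2)^2(Z-z_3)^3(Z-z_4)^4 \]
have a single modulus, yet their monodromy group is commensurable with the higher rank lattice $SL_2(\Z[\frac{1+\sqrt5}{2}])$. This is an instance of the following theorem on the classical hypergeometric function, which also covers many even degrees.

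\begin{theorem}\label{gauss}
Let $a,b\in\Q$ be such that none of $2a$, $2b$, $a+b$, $a-b$ is an integer. Assume that
\begin{enumerate}
\item[(i)] $a$ and $b$ have odd denominators, or
\item[(ii)] $a+b$ and $a-b$ have the same denominator.
\end{enumerate}
Then the totally real field
\[ F=\Q\bigl(\cos2\pi(a+b),\ \cos 2\pi(a-b),\ \cos2\pi a+\cos 2\pi b\bigr) \]
is not $\Q$, and the monodromy group of the differential equation of ${}_2F_1(a,b;a+b;z)$ is, after conjugation, commensurable with the Hilbert modular group $SL_2(O_F)$.
\end{theorem}

We know of no earlier example of a Gauss hypergeometric group which is an irreducible lattice of higher rank. The whole Hilbert modular group can occur.

\begin{corollary}\label{hilbert}
Let $m\geq5$ be prime to $6$. Then $SL_2(\Z[2\cos\frac{2\pi}{m}])$ is generated by the two matrices
\[ \begin{pmatrix}0&-1\\1&-1\end{pmatrix},\qquad
\begin{pmatrix}0&-1\\1&2\cos\frac{2\pi}{m}\end{pmatrix} \]
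of orders $3$ and $m$. In particular, it is a hypergeometric group.
\end{corollary}

For the families considered in \cite{Ve3} we also obtain the answer on the whole homology.

\begin{corollary}\label{whole}
Suppose that $d$ is odd, that all the $k_i$ are prime to $d$, and that the family has a cusp. Then the image of $P_n$ in $GL(H_1(\mathcal X,\Z))$ is thin if and only if $n=4$ and, modulo some divisor $e\geq5$ of $d$, the tuple $k$ is congruent to a permutation of $(l,l,-l,-l)$.
\end{corollary}

\begin{remark}
The parity of $d$ matters. The three families with $d=12$ and
\[ k=(7,5,4,4,4),\quad (7,6,5,3,3),\quad (7,5,3,3,3,3) \]
have a cusp and are thin \cite{DM}. They are cited in \cite{MN} to show that the generation hypothesis there cannot be dropped. By Theorem \ref{main}, it can be dropped for every odd $d$. Theorem \ref{general} below weakens it for all $d$, and removes it when $d\geq 8$ is a power of $2$. We do not obtain a complete classification in even degree.
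\end{remark}

\begin{remark}
We prove nothing about families without a cusp. If $n=4$ and $d$ is prime to $6$, a theorem of Aoki \cite{Ao} shows that the invariant Hermitian form of such a family is definite at some place. So in these degrees Theorem \ref{main} covers every four point family for which $\Gamma(k,d)$ contains a non-trivial unipotent element.
\end{remark}

\subsection{Description of the Proof}

A Gauss hypergeometric group with a cusp is generated by two $2\times2$ matrices $A,B$ such that $A^{-1}B$ is unipotent. If $c$ is the fixed vector of $A^{-1}B$, then $Ac=Bc$. Suppose that $A$ and $B$ have odd order. Then they have square roots $A_0,B_0$ among their own powers, and these have the same determinant $\delta$. By the Cayley--Hamilton theorem,
\[ \tr(A_0)\,A_0c=(A+\delta)c=(B+\delta)c=\tr(B_0)\,B_0c . \]
So the element $A_0^{-1}B_0$ of the monodromy group also fixes the cusp, and in general it is hyperbolic. It is not visible in the local monodromy. We prove in Section \ref{ranktwo} that the square of its eigenvalue generates the whole field $F$, and we find a second element of this kind in case (ii).

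Conjugation by this element spreads one unipotent element into a lattice in the unipotent radical, as in \cite{SV}. Known theorems on unipotent generators (Section \ref{alg}) then give Theorem \ref{gauss}.

For $n\geq5$ we begin as in \cite{Ve3,MN}. The braids on one side of the cusp yield a Heisenberg group, but only over the field generated by the local monodromies on that side. A copy of the rank two group lies across the cusp (Section \ref{gassner}), and its hyperbolic element brings in the roots of unity from the other side. This is done in Section \ref{proofmain}. Corollary \ref{whole} is deduced in Section \ref{homology}.

\section{Algebraic Groups}\label{alg}

Let $G$ be an absolutely almost simple group over a number field $K$. We say that $G$ has {\it higher rank} if $\sum_{v\mid\infty}\operatorname{rank}_{K_v}G\geq2$. We use two known results. The first is due to Tits, Vaserstein, Raghunathan and Venkataramana \cite{Ti,Va,Ra,Ve1}; see \cite[Theorem 4]{Ve3}.

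\begin{theorem}\label{unip}
Suppose that $G$ has higher rank, and let $U^{+}$, $U^-$ be the unipotent radicals of two opposite proper parabolic $K$-subgroups. A subgroup of $G(O_K)$ which contains finite index subgroups of $U^+(O_K)$ and of $U^-(O_K)$ has finite index in $G(O_K)$.
\end{theorem}

For $G=SL_2$ of higher rank, Vaserstein \cite{Va} also shows that the elementary matrices generate $SL_2(O_K)$.

\begin{lemma}[{\cite[\S2.4]{Ve3}}]\label{products}
Let $G_1,\dots,G_m$ be absolutely almost simple groups of higher rank over pairwise non-isomorphic number fields $K_1,\dots,K_m$. A subgroup of $\prod G_i(O_{K_i})$ whose projection to each factor has finite index is itself of finite index.
\end{lemma}

\subsection{The Heisenberg group of an isotropic vector}\label{heis}

Let $E$ be a totally imaginary quadratic extension of a totally real field $K$. Let $(V,h)$ be a non-degenerate Hermitian space over $E$ of dimension at least $3$, with $h$ linear in the first variable. Fix an isotropic vector $c\neq0$, a linear form $\varphi$ with kernel $c^\perp$, and a vector $r$ with $\varphi(r)=1$. Put $W=c^\perp/Ec$.

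The isometries acting trivially on $Ec$, $W$ and $V/c^\perp$ form the unipotent radical $U$ of the stabiliser of $Ec$ in $SU(h)$. The map
\[ \theta:U(K)\to W,\qquad \theta(u)=ur-r \bmod Ec, \]
is a homomorphism, and does not depend on $r$. If $g$ is an isometry with $gc=\lambda c$, then $\varphi(g^{-1}r)=\bar\lambda$. Writing $g_W$ for the action of $g$ on $W$, we get
\begin{equation}\label{conj}
\theta(gug^{-1})=\bar\lambda\, g_W\,\theta(u).
\end{equation}

\begin{lemma}\label{criterion}
Let $\Gamma$ be a subgroup of $U(h)(O_K)$, and let $\Lambda$ be the $\Q$-span of $\theta(\Gamma\cap U)$. Suppose that $\Lambda=W$, that $\varphi(Ac)\neq0$ for some $A\in\Gamma$, and that $SU(h)$ has higher rank. Then $\Gamma$ is commensurable with $SU(h)(O_K)$.
\end{lemma}

\begin{proof}
For $u\in U(K)$ and $v\in c^\perp$, the equation $h(uv,ur)=h(v,r)$ gives
\[ uv=v-\frac{h(v,\theta(u))}{h(c,r)}\,c. \]
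Hence the kernel of $\theta$ consists of the maps $v\mapsto v+\iota\varphi(v)c/h(c,r)$ with $\bar\iota=-\iota$, and the commutator of $u$ and $u'$ is the map with
\[ \iota=h(\theta(u),\theta(u'))-h(\theta(u'),\theta(u)). \]
Now $h$ is non-degenerate on $W\neq0$, and $\Lambda=W$. So, as $u,u'$ run over $\Gamma\cap U$, these values span the imaginary elements of $E$ over $\Q$. Also $\theta(\Gamma\cap U)$ has finite index in the lattice $\theta(U(O_K))$. Therefore $\Gamma\cap U$ has finite index in $U(O_K)$.

The isotropic vectors $c$ and $Ac$ are not orthogonal, so $AUA^{-1}$ is opposite to $U$. Theorem \ref{unip} applies to $\Gamma\cap SU(h)$. This subgroup has finite index in $\Gamma$, since the determinant of an integral isometry is a root of unity in $E$.
\end{proof}

\section{The Gassner Representation at a Cusp}\label{gassner}

\begin{notation}
Put $\zeta=e^{2\pi i/d}$, $E=\Q(\zeta)$, $K=E\cap\R$, $t_i=\zeta^{k_i}$ and $\Gamma=\Gamma(k,d)$. By (\ref{data}) the $t_i$ differ from $1$, have product $1$ and generate $E$. In this section $d$ may be even or odd.
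\end{notation}

The deck group makes $V$ a vector space over $E$. The intersection form gives a non-degenerate Hermitian form $h$ on $V$, and $\Gamma\subset U(h)(O_K)$ for the integral structure given by $H_1(\mathcal X,\Z)$. At the place $\zeta\mapsto\zeta^f$ the signature of $h$ is, up to order,
\begin{equation}\label{signature}
\Bigl(\sum_i\{fk_i/d\}-1,\ \sum_i\{-fk_i/d\}-1\Bigr),
\end{equation}
where $\{\ \}$ denotes the fractional part \cite[\S2]{DM}.

\subsection{Action of the pure braid group}

We recall the description of $V$ by the Gassner representation (compare \cite[\S3]{Ve3}), without assuming that the $k_i$ are prime to $d$.

Take $\infty$ as base point, and choose a standard system of loops $\gamma_1,\dots,\gamma_n$ around the branch points. They generate the fundamental group $\pi$ of the punctured sphere, with the one relation $\gamma_1\cdots\gamma_n=1$. Let $\pi$ act on $E$ by the character $\chi(\gamma_i)=t_i$. The primitive part of the homology of the punctured covering is $H_1(\pi,E)$. The class of a loop around a puncture is fixed by a non-trivial deck transformation, so its primitive component is zero. Hence $V=H_1(\pi,E)$.

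Let $v_1,\dots,v_n$ be the standard basis of $E^n$. To a word $g$ in the $\gamma_i$ attach the chain $[g]\in E^n$ defined by
\[ [\gamma_i]=(1-t_i)v_i,\qquad [gg']=[g]+\chi(g)[g'] . \]
The coordinates of $[g]$ add up to $1-\chi(g)$. For an interval $J\subset[1,n]$, let $\gamma_J$ be the product of the $\gamma_j$, $j\in J$, in increasing order, and put
\[ t_J=\chi(\gamma_J),\qquad
w_J=[\gamma_J]=\sum_{j\in J}\Bigl(\prod_{i\in J,\ i<j}t_i\Bigr)(1-t_j)v_j . \]
Computing $H_1$ from the presentation of $\pi$, we get
\[ V=\Bigl\{\sum c_iv_i:\ \sum c_i=0\Bigr\}\Big/Ew_{[1,n]},\qquad \dim_E V=n-2 . \]

By Artin's theorem \cite{Bi}, a pure braid sends each $\gamma_i$ to a conjugate $g_i\gamma_ig_i^{-1}$. It therefore sends $v_i$ to $\chi(g_i)v_i+[g_i]$. In particular, an inner automorphism acts on $V$ by a root of unity. The Dehn twist around the points of an interval $J$ conjugates the $\gamma_j$, $j\in J$, by $\gamma_J$, and fixes the other generators. Its action $T_J$ is thus
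\begin{equation}\label{twist}
T_Jv_j=t_Jv_j+w_J\quad(j\in J),\qquad T_Jv_j=v_j\quad(j\notin J).
\end{equation}
It fixes $w_I$ for every interval $I\supset J$.

\subsection{A cusp}\label{cusp}

Let $S$ be a cusp and $S'$ its complement. Number the points so that $S=[1,s]$; then $2\leq s\leq n-2$. We have $w_{[1,n]}=w_S+w_{S'}$, and the class $c\in V$ of $w_S$ is non-zero. The linear form $\varphi(\sum c_iv_i)=\sum_{i\in S}c_i$ is well defined on $V$. By (\ref{twist}), $C=T_S$ is the transvection
\[ Cv=v+\varphi(v)c . \]
Since $C$ is unitary, $\ker\varphi=c^\perp$. In particular $c$ is isotropic.

The points may be renumbered in any way within $S$ and within $S'$, with the new loops chosen so that the curve enclosing $S$ is the same. This changes the vectors $v_i$, but not $V$, $\Gamma$, $C$ or the line $Ec$. So any given $i\in S$ and $j\in S'$ may be taken to be $s$ and $s+1$.

\begin{lemma}\label{plane}
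Put $x=t_s$, $y=t_{s+1}$, $r=v_s-v_{s+1}$, $A=T_{[s,s+1]}$ and $B=AC$. Let $\Pi$ be the plane $Ec+Er$. Then $(g-1)V\subset\Pi$ for all $g\in\langle A,C\rangle$. In the basis $c,r$ of $\Pi$,
\begin{equation}\label{AC}
A=\begin{pmatrix}1&0\\-(1-x)(1-y)&xy\end{pmatrix},\qquad
C=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\end{equation}
In particular $\varphi(Ac)\neq0$. In the basis $c,Ac$ of $\Pi$,
\begin{equation}\label{companion}
A=\begin{pmatrix}0&-xy\\1&1+xy\end{pmatrix},\qquad
B=\begin{pmatrix}0&-xy\\1&x+y\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{twist}),
\[ Av_s=v_s-x(1-y)r,\qquad Av_{s+1}=v_{s+1}+(1-x)r. \]
So $(A-1)V\subset Er$ and $Ar=xyr$. Since $(C-1)V= Ec$, the first assertion follows. As $t_S=1$, the coefficient of $v_s$ in $w_S$ is $x^{-1}(1-x)$. This gives $Ac=c-(1-x)(1-y)r$. Also $\varphi(r)=1$, so $Cr=r+c$. This proves (\ref{AC}).

On $\Pi$, both $A$ and $B$ have determinant $xy$, and their traces are $1+xy$ and $x+y$. Since $Bc=Ac$, we obtain (\ref{companion}).
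\end{proof}

\section{Hypergeometric Groups of Rank Two}\label{ranktwo}

Let $a,b\in\Q$, $x=e^{2\pi ia}$ and $y=e^{2\pi ib}$. We call the pair $(x,y)$ {\bf admissible} if $x,y\neq\pm1$, $y\neq x^{\pm1}$, and
\begin{enumerate}
\item[(i)] $x$ and $y$ have odd order, or
\item[(ii)] $xy$ and $x/y$ have the same order.
\end{enumerate}
These conditions are symmetric in $x$ and $y$, and they are the hypotheses of Theorem \ref{gauss}. By Levelt's theorem \cite[\S3]{BH}, the monodromy group in that theorem is generated by the matrices (\ref{companion}).

\begin{notation}
Put $\alpha=\pi(a+b)$, $\beta=\pi(a-b)$, $p=2\cos\alpha$, $q=2\cos\beta$, and
\[ M_\psi=\begin{pmatrix}0&-1\\1&2\cos\psi\end{pmatrix},\qquad
\Delta=\langle M_\alpha,M_\beta\rangle\subset SL_2(\R). \]
\end{notation}

In the basis $e_1=c$, $e_2=e^{-i\alpha}Ac$ the matrices (\ref{companion}) become
\begin{equation}\label{scalar}
A=e^{i\alpha}M_\alpha,\qquad B=e^{i\alpha}M_\beta .
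\end{equation}
So $\langle A,B\rangle$ is commensurable with $\Delta$. Adding $1$ to $a$ or to $b$ multiplies $M_\alpha$ and $M_\beta$ by $-1$ and conjugates them by $\operatorname{diag}(1,-1)$. This affects none of the statements below. We have
\begin{equation}\label{pq}
pq=x+\bar x+y+\bar y,\qquad p^2-q^2=(x-\bar x)(y-\bar y),
\end{equation}
and the field of Theorem \ref{gauss} is $F=\Q(p^2,q^2,pq)$. For an admissible pair, $p^2\neq q^2$, and $xy$ and $x/y$ have order at least $3$. In particular $p$, $q$, $\sin\alpha$ and $\sin\beta$ are non-zero.

\subsection{A hyperbolic element at the cusp}

\begin{proposition}\label{key}
Let $(x,y)$ be admissible. Then there are $H\in\Delta$ and $\lambda\in\R$ such that
\[ He_1=\lambda e_1\qquad\text{and}\qquad \Q(\lambda^2)=F\neq\Q . \]
\end{proposition}

\begin{proof}
If $\sin\psi\neq0$, induction on $\mu$ gives
\begin{equation}\label{power}
M_\psi^{\mu}e_1=\frac1{\sin\psi}\begin{pmatrix}-\sin(\mu-1)\psi\\ \sin\mu\psi\end{pmatrix}.
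\end{equation}
In each of the two cases below we find $H$ with $\lambda^2\neq1$ and $\Q(\lambda^2)=F$. This suffices. Indeed, $H$ has determinant one and its entries are algebraic integers. So $\lambda^2$ is a positive unit other than $1$, and is therefore irrational.

\medskip
{\it Case 1: $x$ and $y$ have odd order.} Choose $a$ and $b$ with even numerators. Then $\eta=e^{i\alpha}$ and $\rho=e^{i\beta}$ are $N$-th roots of unity for some odd $N$. Put $\mu=(N+1)/2$, $p_0=2\cos\mu\alpha$ and $q_0=2\cos\mu\beta$. Modulo $2\pi$ we have $2\mu\alpha\equiv\alpha$ and $(\mu-1)\alpha\equiv-\mu\alpha$, and likewise for $\beta$. So (\ref{power}) gives
\[ M_\alpha^\mu e_1=\frac1{p_0}\begin{pmatrix}1\\1\end{pmatrix},\qquad
M_\beta^\mu e_1=\frac1{q_0}\begin{pmatrix}1\\1\end{pmatrix}. \]
Take $H=M_\alpha^{-\mu}M_\beta^{\mu}$. Then $\lambda=p_0/q_0$, and
\begin{equation}\label{lambda}
\lambda^2=\frac{p+2}{q+2}\neq1 .
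\end{equation}

Let $\tau$ be the automorphism of $\Q(e^{2\pi i/N})$ which squares the $N$-th roots of unity. It preserves every subfield. We have $\tau(p_0)=p$ and $\tau(p)=p^2-2$, and likewise for $q$. Hence
\[ F=\Q(p,q)=\Q(p^2,q^2),\qquad \Q(\lambda^2)=\Q(p^2/q^2). \]
Consider an automorphism of $\Q(e^{2\pi i/N})$ which fixes $p^2/q^2$, and denote its action by a prime. Then $p'q=\pm pq'$. We must show that it fixes $p^2$ and $q^2$.

Suppose that $p'q=pq'$. Applying $\tau$ gives
\[ (p'^2-2)(q^2-2)=(p^2-2)(q'^2-2). \]
So the pairs $\{p'^2,q^2\}$ and $\{p^2,q'^2\}$ have the same product and the same sum, and hence coincide. Since $p^2\neq q^2$, we get $p'^2=p^2$ and $q'^2=q^2$.

It remains to exclude $p'q+pq'=0$. This equation says that the eight roots of unity
\begin{equation}\label{eight}
\eta'^{\pm1}\rho^{\pm1},\qquad \eta^{\pm1}\rho'^{\pm1}
\end{equation}
have sum zero. Applying powers of $\tau$, we see that their power sums $s_1,s_2,s_4,s_8$ all vanish. Let $f(X)=\prod(1-\xi X)$, where $\xi$ runs over (\ref{eight}). Then $\log f=-\sum s_jX^j/j$, so the coefficients of $X$, $X^2$ and $X^4$ in $f$ vanish. The numbers (\ref{eight}) form four inverse pairs, so $f$ is palindromic. Thus
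\[ f=1+\epsilon X^3+\epsilon X^5+X^8 \]
for some $\epsilon$. The coefficient of $X^8$ in $\log f$ is $1-\epsilon^2$, so $\epsilon=\pm1$ and $f=(1+\epsilon X^3)(1+\epsilon X^5)$. All the $\xi$ have odd order, so $\epsilon=-1$.

The list (\ref{eight}) therefore consists of the cube roots and the fifth roots of unity. In particular it contains $1$. Hence $\eta$ and $\rho$ have the same order, and one of $\rho^2$, $\eta^2$ is in the list. The common order is then $3$ or $5$, and the order of every member of the list divides it. This is a contradiction.

\medskip
{\it Case 2: $xy$ and $x/y$ have the same order $m$, and we are not in Case 1.} We first check that $(-x)^m=1$. If $m$ is even, then $x^m=(xy)^{m/2}(x/y)^{m/2}=1$. If $m$ is odd, then $x^{2m}=1$, and $x^m=1$ would put us in Case 1; so $x^m=-1$.

We may therefore choose $\mu,\nu$ with $(xy)^\mu=(x/y)^\nu=-x$. This means that $\mu\alpha\equiv\nu\beta\equiv\pi a+\pi/2$ modulo $\pi$. By (\ref{power}),
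\[ M_\alpha^\mu e_1=\frac{\pm1}{\sin\alpha}\begin{pmatrix}-\cos\pi b\\ \cos\pi a\end{pmatrix},\qquad
M_\beta^\nu e_1=\frac{\pm1}{\sin\beta}\begin{pmatrix}-\cos\pi b\\ \cos\pi a\end{pmatrix}. \]
Take $H=M_\alpha^{-\mu}M_\beta^\nu$. Then
\[ \lambda^2=\frac{\sin^2\alpha}{\sin^2\beta}=\frac{4-p^2}{4-q^2}\neq1 . \]

Both $x$ and $y$ lie in $\Q(e^{2\pi i/m})$, and $p^2=2+xy+\overline{xy}$ generates the real subfield. So $F=\Q(\cos\frac{2\pi}{m})$. After a Galois conjugation we may assume that $x/y=e^{2\pi i/m}$. Then $xy=e^{\pm2\pi ij/m}$ with $2\leq j\leq m/2$. Put $g(\psi)=\sin j\psi/\sin\psi$. The images of $\lambda^2$ under the embeddings of $F$ are the numbers $g(l\pi/m)^2$, where $1\leq l\leq m/2$ and $\gcd(l,m)=1$. So it is enough to show that
\[ |g(\psi)|<g(\pi/m)\qquad\text{for }\ \pi/m<\psi\leq\pi/2 . \]
On $(0,\pi/j]$ the function $g(\psi)=\sum_{l=0}^{j-1}\cos((j-1-2l)\psi)$ is non-negative and strictly decreasing. For $\pi/j\leq\psi\leq\pi/2$ we have
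\[ |g(\psi)|\leq\frac1{\sin(\pi/j)}<\frac1{\sin(\pi/2j)}=g(\pi/2j)\leq g(\pi/m). \qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{gauss}}\label{proofgauss}

Let $\Delta^+$ be the normal subgroup of $\Delta$, of index at most two, formed by the words of even length. In the basis $e_1,pe_2$,
\[ M_\alpha=\frac1p\begin{pmatrix}0&-p^2\\1&p^2\end{pmatrix},\qquad
M_\beta=\frac1p\begin{pmatrix}0&-p^2\\1&pq\end{pmatrix}. \]
So in this basis $\Delta^+\subset SL_2(F)$. Its entries have bounded denominators, since in the basis $e_1,e_2$ they are algebraic integers. Hence $\Delta^+\cap SL_2(O_F)$ has finite index in $\Delta$.

The element $M_\alpha^{-1}M_\beta\in\Delta^+$ fixes $e_1$ and sends $e_2$ to $e_2+(q-p)e_1$. It is thus a non-trivial upper unipotent matrix. Conjugation by the element $H$ of Proposition \ref{key} multiplies the off-diagonal entry of such a matrix by $\lambda^2$, and $\Z[\lambda^2]$ has finite index in $O_F$. So $\Delta^+$ contains a finite index subgroup of the upper unipotent group over $O_F$.

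Since $M_\alpha e_1=e_2$, conjugation by $M_\alpha$ gives the same for the lower unipotent group. As $F\neq\Q$ is totally real, Theorem \ref{unip} shows that $\Delta^+\cap SL_2(O_F)$ has finite index in $SL_2(O_F)$. \qed

\subsection{Proof of Corollary \ref{hilbert}}

Take $\alpha=2\pi/3$ and $\beta=2\pi/m$, that is, $a=\frac13+\frac1m$ and $b=\frac13-\frac1m$. We are in Case 1 of Proposition \ref{key}, with $p=-1$. Here $O_F=\Z[q]$, and $\Delta\subset SL_2(O_F)$ in the basis $e_1,e_2$. By (\ref{lambda}), $\lambda^{-2}=q+2$, so $\Z[\lambda^{-2}]=O_F$. The off-diagonal entry of $M_\alpha^{-1}M_\beta$ is
\[ q+1=\rho^{-1}\,\frac{1-\rho^3}{1-\rho},\qquad \rho=e^{2\pi i/m}, \]
which is a unit because $3\nmid m$. So $\Delta$ contains all upper elementary matrices over $O_F$. Conjugating by $M_\alpha$ gives all the lower ones. These generate $SL_2(O_F)$ by \cite{Va}. \qed

\section{Proof of Theorem \ref{main}}\label{proofmain}

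We keep the notation of Section \ref{gassner}.

\subsection{Four branch points}\label{four}

Let $n=4$ and let $d$ be odd. Then $s=2$, $(t_1,t_2,t_3,t_4)=(\bar x,x,y,\bar y)$ and $V=\Pi$. The pure mapping class group of the four-punctured sphere is generated by the twists around $\{1,2\}$ and $\{2,3\}$, and inner automorphisms of $\pi$ act on $V$ by roots of unity. So, up to finitely many scalars, $\Gamma$ is the group $\langle A,C\rangle=\langle A,B\rangle$ of Lemma \ref{plane}.

Suppose that $y\neq x^{\pm1}$. Then $(x,y)$ is admissible. The basis $e_1=c$, $pe_2=(1+\overline{xy})Ac$ of Subsection \ref{proofgauss} is a basis of $V$ over $E$, and in it $\Gamma$ is commensurable with $SL_2(O_F)$. So $\Gamma$ is commensurable with the group of integral points of the $\Q$-subgroup $R_{F/\Q}SL_2$ of $GL_\Q(V)$, and is arithmetic.

Suppose that $y=x^{\pm1}$. This says precisely that $k$ is congruent to a permutation of $(l,l,-l,-l)$. Then $x$ has order $d$, and after renumbering $S'$ we may assume that $y=\bar x$. By (\ref{AC}),
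\[ A=\begin{pmatrix}1&0\\-\kappa&1\end{pmatrix},\qquad
C=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \kappa=2-x-\bar x . \]
If $d=3$, then $\kappa=3$, and these matrices generate $\Gamma_1(3)$. So $\Gamma$ is arithmetic.

Let $d\geq5$. Since $K=\Q(\kappa)$, the logarithms of $A$ and $C$ generate $\mathfrak{sl}_2(K)$ as a Lie algebra over $\Q$. So the Zariski closure of $\langle A,C\rangle$ over $\Q$ is $R_{K/\Q}SL_2$. At the place $x\mapsto-e^{\pi i/d}$ we have $\kappa=4\cos^2(\pi/2d)$. There $\langle A,C\rangle$ is conjugate to the triangle group $(d,\infty,\infty)$, of index two in the Hecke group $(2,2d,\infty)$, and so is discrete in $SL_2(\R)$. No finite index subgroup of $SL_2(O_K)$ is discrete in $SL_2(\R)$, because $K\neq\Q$. Hence $\Gamma$ is thin.

\subsection{Five or more branch points}

The next theorem holds in every degree. If admissible pairs are left out of its statement, it becomes the criterion of \cite{MN}.

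\begin{theorem}\label{general}
Let $n\geq5$, and let $S$ be a cusp with complement $S'$. Assume the following for each $I\in\{S,S'\}$ with $|I|\geq3$: the field $E$ is generated by the $t_i$, $i\in I$, together with those $t_j$, $j\notin I$, for which $(t_i,t_j)$ is admissible for some $i\in I$. Assume also that $SU(h)$ has higher rank, which is automatic if $d\neq3,4,6$. Then $\Gamma$ is commensurable with $SU(h)(O_K)$.
\end{theorem}

\begin{proof}
The form $h$ is isotropic, so $SU(h)$ has higher rank if $K\neq\Q$, that is, if $d\neq3,4,6$. Define $W$, $U$, $\theta$ and $\Lambda$ as in Subsection \ref{heis}. By Lemmas \ref{criterion} and \ref{plane}, we need only show that $\Lambda=W$. Now $W=W_S\oplus W_{S'}$, where
\[ W_I=\Bigl\{\sum_{i\in I}c_iv_i:\ \sum c_i=0\Bigr\}\Big/Ew_I \]
has dimension $|I|-2$. The two sides play the same role, so it is enough to assume that $s\geq3$ and to show that $\Lambda_S=\Lambda\cap W_S$ equals $W_S$. Put
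\[ L=\{t\in E:\ t\Lambda_S\subset\Lambda_S\}. \]
This is a $\Q$-subalgebra of $E$, hence a subfield, and it is stable under complex conjugation because $E/\Q$ is abelian. We show that $\Lambda_S$ spans $W_S$ over $E$ and that $L=E$.

\medskip
{\it Step 1: braids inside $S$.} Let $\Gamma_S$ be the group generated by the $T_J$ for intervals $J\subset S$. It fixes $w_S$ and the $v_j$, $j\in S'$. It acts on the affine space
\[ \mathbb A=\Bigl\{\sum_{i\in S}c_iv_i:\ \sum c_i=1\Bigr\}\Big/Ew_S, \]
whose space of translations is $W_S$. An element of $\Gamma_S$ which acts on $\mathbb A$ as a translation lies in $U$. Computing $\theta$ with the vector $v_1-v_n$, we see that its image under $\theta$ is the translation vector.

For $i\in S$, let $\xi_i$ be the homothety $v\mapsto t_iv+(1-t_i)v_i$ of $\mathbb A$. For an interval $J\subset S$, the product $\xi_J$ of the $\xi_j$, $j\in J$, in increasing order is $v\mapsto t_Jv+w_J$. In particular $\xi_S=1$. By (\ref{twist}), and since $T_J$ fixes $w_J$, we have $T_J^{\pm1}v_j=\xi_J^{\pm1}v_j$ for $j\in J$.

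It follows that, for $1\leq j<s$, the element $T_{[1,j]}T_{[j+1,s]}^{-1}$ agrees with $\xi_{[1,j]}=\xi_{[j+1,s]}^{-1}$ at all the points $v_i$, $i\in S$, and hence on all of $\mathbb A$. So every $\xi_i$ is induced by an element of $\Gamma_S$.

This element fixes $c$ and acts on $W_S$ by the scalar $t_i$. By (\ref{conj}), $t_i\in L$ for all $i\in S$. The commutator of $\xi_i$ and $\xi_j$ is the translation by
\[ (1-t_i)(1-t_j)(v_i-v_j). \]
These vectors lie in $\Lambda_S$, and they span $W_S$ over $E$.

\medskip
{\it Step 2: braids across the cusp.} Let $i\in S$ and $j\in S'$ be such that $(x,y)=(t_i,t_j)$ is admissible. By Subsection \ref{cusp}, we may apply Lemma \ref{plane} to this pair without changing the line $Ec$. By Proposition \ref{key} and (\ref{scalar}), there is $g\in\langle A,C\rangle$ with $gc=\omega\lambda c$, where $\omega$ is a root of unity, $\lambda$ is real and $\Q(\lambda^2)=F$.

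The element $g$ preserves $c^\perp$, so
\[ (g-1)c^\perp\subset\Pi\cap c^\perp=Ec. \]
Thus $g_W=1$. By (\ref{conj}), $\Lambda$ is stable under multiplication by $\bar\omega\lambda$, and so is $\Lambda_S$. Hence $L$ contains $\bar\omega\lambda$, its conjugate $\omega\lambda$, and their product $\lambda^2$. Therefore $F\subset L$.

By Step 1, $x\in L$, and $x\neq\bar x$. The identities (\ref{pq}) now give $y+\bar y\in L$ and $y-\bar y\in L$. So $t_j=y\in L$.

By the hypothesis of the theorem, the elements found in Steps 1 and 2 generate $E$. So $L=E$ and $\Lambda_S=W_S$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $d$ be odd and $n\geq5$. For any $i$ and $j$, either $t_j=t_i^{\pm1}$ or the pair $(t_i,t_j)$ is admissible. So the first hypothesis of Theorem \ref{general} always holds, and $\Gamma$ is arithmetic if $SU(h)$ has higher rank.

Otherwise $d=3$ and $h$ has signature $(1,n-3)$ up to order. By (\ref{signature}), after replacing $k$ by $-k$ if necessary, the weights $\mu_i=\{k_i/3\}$ have sum $2$. Whenever $\mu_i+\mu_j<1$, the number $(1-\mu_i-\mu_j)^{-1}$ is the integer $3$. Under this integrality condition the monodromy group is a lattice in $PU(1,n-3)$, by \cite[Theorem 11.4]{DM}. It is contained in the image of the discrete group $U(h)(\Z)$, and so has finite index in it.

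Together with Subsection \ref{four}, this proves the theorem.
\end{proof}

\begin{remark}
Theorem \ref{general} also shows that $\Gamma$ is arithmetic whenever $d\geq8$ is a power of $2$, $n\geq5$ and there is a cusp. If two of the $t_i$ equal $-1$, take these two as the cusp; the others generate $E$. Otherwise, each side with at least three points carries some $x\neq\pm1$. Any $t_j\notin\Q(x)$ has larger order than $x$. So $xt_j$ and $x/t_j$ have the same order, and $(x,t_j)$ is admissible.
\end{remark}

\section{Monodromy on the Whole Homology}\label{homology}

We now prove Corollary \ref{whole}. We have $H_1(\mathcal X,\Q)=\bigoplus V_e$, where $e$ runs over the divisors $e>1$ of $d$, and $P_n$ acts on $V_e$ with image $\Gamma(k,e)$. Since the $k_i$ are prime to $d$, each pair $(k,e)$ satisfies (\ref{data}) and has a cusp. Let $\widetilde\Gamma\subset\prod\Gamma(k,e)$ be the image of $P_n$.

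A surjective morphism of $\Q$-groups takes arithmetic groups to arithmetic groups \cite[\S8]{Bo}. So $\widetilde\Gamma$ is thin if some $\Gamma(k,e)$ is thin. By Theorem \ref{main}, some $\Gamma(k,e)$ is thin exactly in the case described in the corollary. Assume from now on that we are not in that case. All the $\Gamma(k,e)$ are then arithmetic, and it is enough to show that $\widetilde\Gamma$ has finite index in their product.

If $n=4$, write the exponents as $\pm l_1,\pm l_2$, with the signs chosen so that $l_1\equiv l_2\pmod3$ if $3\mid d$. By our assumption, $l_1+l_2$ is prime to $d$. So the field $F$ attached to $(k,e)$ is $K_e=\Q(\cos\frac{2\pi}e)$. Thus, for every $n\geq 4$ and every $e\geq5$, the group $\Gamma(k,e)$ is commensurable with $G_e(O_{K_e})$, where $G_e$ is $SL_2$ or a special unitary group, and has higher rank. The field $K_e$ has conductor $e$, so these fields are pairwise non-isomorphic. If $3\nmid d$, Lemma \ref{products}, applied to a finite index subgroup of $\widetilde\Gamma$, finishes the proof.

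Suppose that $3\mid d$, and let $\Gamma'$ be the kernel of $\widetilde\Gamma\to\Gamma(k,3)$. Fix a divisor $e\geq5$. There are $i\neq j$ with
\[ k_i\equiv k_j\pmod 3,\qquad 3(k_i+k_j)\not\equiv0\pmod e . \]
For $n=4$, take the exponents $l_1,l_2$. For $n\geq5$, three of the exponents agree modulo $3$; if all three pairs among them failed, then $e$ would divide $6k_i$, which is impossible.

By the proof of Lemma \ref{plane}, a twist around $z_i$ and $z_j$ acts as a complex reflection with eigenvalue $t_it_j$. Its cube is therefore trivial on $V_3$ and is not scalar on $V_e$. So the image of $\Gamma'$ in $\Gamma(k,e)$ is a non-central normal subgroup. By the normal subgroup theorem of Margulis \cite{Ma}, it has finite index.

Lemma \ref{products} now shows that $\Gamma'$ has finite index in $\prod_{e\geq5}\Gamma(k,e)$. Since $\widetilde\Gamma$ maps onto $\Gamma(k,3)$, it has finite index in the full product. \qed

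\end{document}
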